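\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Rn}{{\mathbb R}^n}
\newcommand{\Rk}{{\mathbb R}^k}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vcap}{\operatorname{cap}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bv}{\mathbf v}
\newcommand{\bb}{\mathbf b}

\begin{document}

\title[Riesz capacity under symmetrization]{Riesz capacity under Steiner symmetrization, and sharp comparison with variational capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 31B15. Secondary 31C45, 35J92, 46E35}
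\keywords{Isoperimetric, Riesz kernel, rearrangement, nonlinear potential theory.}

\begin{abstract}
Steiner symmetrization along $k$-dimensional slices is shown to decrease the Riesz $p$-capacity of every compact set in $\Rn$ precisely when $p \leq k-2$ or $p \geq n-2$. A P\'olya--Szeg\H{o} principle for Sobolev norms of higher order holds in exactly the corresponding ranges. The method also bounds Riesz capacity from below in terms of nonlinear variational capacity, with equality for balls. In particular, conformal capacity is dominated by logarithmic capacity in all dimensions.
\end{abstract}

\maketitle

\section{\bf Introduction and results}

Steiner invented symmetrization in order to attack the isoperimetric problem, and a century later P\'olya and Szeg\H{o} made it into a general tool of mathematical physics. Cut a conductor into parallel slices, replace each slice with a centered disk of the same area, and the electrostatic capacity goes down. Does the same happen when the charges repel according to some other power law?

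To state the question, take $n \geq 2$ and $0 \leq p<n$, and define the kernel
\[
G_p(r)= r^{-p} \quad (p>0), \qquad G_0(r)=\log 1/r .
\]
The $p$-energies of a measure $\mu$ and of a nonempty compact set $K \subset \Rn$ are
\[
I_p(\mu)=\iint G_p(|\zeta-\zeta'|)\,d\mu(\zeta)d\mu(\zeta'), \qquad V_p(K)=\min_\mu I_p(\mu),
\]
where $\mu$ ranges over probability measures on $K$. The Riesz $p$-capacity is $C_p=V_p^{-1/p}$ when $p>0$, and $C_0=e^{-V_0}$ is the logarithmic capacity.

Fix $1 \leq k \leq n$ and write points of $\Rn$ as $(x,y) \in \Rk \times \R^{n-k}$. The \textbf{$k$-symmetrization} $K^\sharp$ is the compact set obtained by replacing each nonempty slice $\{x : (x,y) \in K\}$ with the closed ball in $\Rk$ that is centered at the origin and has the same measure. Thus $k=1$ gives Steiner's original construction, $k=n-1$ gives a solid of revolution, and $k=n$ gives a ball.

\begin{theorem*}[Classical; see \cite{PS51,S72,W83,B04}]
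If $n-2 \leq p<n$ then $C_p(K^\sharp) \leq C_p(K)$.
\end{theorem*}

In this range the capacity is the minimum of a Sobolev energy of order at most $1$, which decreases under rearrangement. Below the Newtonian exponent $n-2$ the order exceeds $1$, and both the rearrangement inequality and the maximum principle for potentials are lost. This paper determines what becomes of the theorem there.

\subsection*{\bf Results for symmetrization}

As $p$ decreases, the inequality first breaks down and then returns.

\begin{theorem}[Symmetrization of Riesz capacity] \label{th:symm}
Let $n \geq 2$, $1 \leq k \leq n$ and $0 \leq p<n$. The inequality
\[
C_p(K^\sharp) \leq C_p(K)
\]
holds for all compact sets $K \subset \Rn$ if and only if
\[
p \leq k-2 \qquad \text{or} \qquad p \geq n-2 .
\]
When $k-2<p<n-2$, it fails for some finite union of closed balls.
\end{theorem}

The proof is in Section~\ref{sec:symmproof}. In $3$ dimensions, for example, symmetrization about a line decreases the logarithmic capacity ($p=0$) and the Newtonian capacity ($p=1$), and yet can increase the $p$-capacity for each exponent in between. Symmetrization about a hyperplane ($k=1$) fails for every $p \in [0,n-2)$. The counterexamples are stacks of parallel plates, and they show that polarization fails too.

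When $k=n$ the exceptional interval is empty. Hence the ball minimizes $p$-capacity among sets of given volume for every $p$, which answers a problem recorded by Mattila \cite[p.\,193]{M90} and Laugesen \cite[Problem 2.2]{L22}. The theorem also explains why that problem cannot be solved by iterating a general inequality for Steiner symmetrization or polarization.

\subsection*{\bf Results for variational capacity}

A second generalization of electrostatic capacity changes the Dirichlet integral instead of the kernel. For $1<\alpha \leq n$ and a compact set $K$ in the ball $B_L=\{|x|<L\}$, let
\[
\vcap_\alpha(K,B_L)=\inf \Big\{ \int |\nabla u|^\alpha \, dx : u \in C_c^\infty(B_L), \ u \geq 1 \text{ on } K \Big\} .
\]
Write $r_{\alpha,L}(K)$ for the radius of the centered closed ball having the same capacity in $B_L$, and call
\[
r_\alpha(K)=\lim_{L \to \infty} r_{\alpha,L}(K)
\]
the \textbf{$\alpha$-radius} of $K$. If $\alpha<n$ then the usual variational $\alpha$-capacity of $K$ is a constant multiple of $r_\alpha(K)^{n-\alpha}$. If $\alpha=n$ then $r_n$ is the conformal capacity at infinity, the $n$-Laplace analogue of planar logarithmic capacity \cite{CC05}.

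The two families of capacities meet at $\alpha=2$, $p=n-2$. Laugesen \cite[Section 3]{L22} remarked on the apparent lack of a direct relationship elsewhere. They turn out to be related by a sharp inequality. Define
\begin{equation} \label{eq:pstar}
p_n(\alpha)=
\begin{cases}
n+\alpha-4 & \text{if } 1<\alpha \leq 2, \\
(n-\alpha)/(\alpha-1) & \text{if } 2 \leq \alpha \leq n .
\end{cases}
\end{equation}

\begin{theorem}[Riesz capacity dominates variational capacity] \label{th:var}
Let $n \geq 2$, $1<\alpha \leq n$ and $0 \leq p \leq p_n(\alpha)$. Every compact set $K \subset \Rn$ satisfies
\[
\frac{C_p(K)}{C_p(\overline{B_1})} \geq r_\alpha(K),
\]
and equality holds for balls. That is, the ball minimizes Riesz $p$-capacity among sets of given variational $\alpha$-capacity.
\end{theorem}

See Section~\ref{sec:varproof} for the proof. The choice $\alpha=n$, $p=0$ gives
\[
r_n(K) \leq C_0(K)/C_0(\overline{B_1}) .
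\]
The two sides are equal in the plane, by Szeg\H{o}'s identification of the transfinite diameter with the capacity defined by the Green function. Half of that identity therefore survives in all dimensions.

The closest earlier result is due to Su, Sun and Xiong, as reported in \cite[Section 2]{CL26}. They proved the case $\alpha=2$, $p=0$, $n \geq 4$ of Theorem~\ref{th:var}, and hence the case $k=n \geq 4$, $p=0$ of Theorem~\ref{th:symm}. They also compared Newtonian capacity with the Riesz capacities of larger exponent; for exponent $n-1$ see also Deng \cite{D26}. These inequalities, like the case $\alpha=2$ of Theorem~\ref{th:var}, belong to the program on capacity ratios of Clark and Laugesen \cite{CL24}. For comparisons between linear and nonlinear capacities with unspecified constants, see Adams and Hedberg \cite[Chapter 5]{AH96}.

The idea of the proof is to place finitely many charges on the level sets of $\alpha$-capacitary potentials, using one potential for each charge. Far away the level sets are almost spheres, and so the charges can copy any given configuration. A maximum principle shows that the least energy, suitably rescaled, behaves like a concave function of the level. Hence the configuration can be brought in to the conductors at no cost in energy.

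Maximum principles involving several points go back to Gabriel \cite{G55}. They were applied to Brunn--Minkowski inequalities for capacity by Borell \cite{B83} and Colesanti and Salani \cite{CS03}, and recently to nonconvex sets by Akman \cite{A26}. As in those works, our points move with speed inversely proportional to the gradient of the potential. There the gradients at the different points are parallel, whereas here they are unrelated. We handle that difficulty by generating all the tangential displacements from the same infinitesimal rotations.

\subsection*{\bf Results for Sobolev norms}

For real-valued $u \in C_c^\infty(\Rn)$, let $u^\sharp \geq 0$ be the $k$-symmetrization of the positive part of $u$. It is the continuous function with $\{u^\sharp \geq t\}=\{u \geq t\}^\sharp$ for all $t>0$. Symmetrization creates corners, and so one cannot hope to control high order derivatives of $u^\sharp$. One can ask instead for a majorant.

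\begin{theorem}[P\'olya--Szeg\H{o} principle of higher order] \label{th:sob}
Let $n \geq 2$, $1 \leq k \leq n$ and $0<s<n/2$. The following are equivalent.
\begin{enumerate}
\item[(i)] For each real $u \in C_c^\infty(\Rn)$ there is a function $v \in \dot H^s(\Rn)$, radial in $x \in \Rk$, such that
\[
v \geq u^\sharp \ \text{a.e.} \qquad \text{and} \qquad \lVert (-\Delta)^{s/2} v \rVert_{L^2} \leq \lVert (-\Delta)^{s/2} u \rVert_{L^2} .
\]
\item[(ii)] Either $s \leq 1$ or $s \geq 1+(n-k)/2$.
\end{enumerate}
\end{theorem}

The theorem is proved in Section~\ref{sec:sobproof}. For $s \leq 1$ one may take $v=u^\sharp$, and for $k=n$, $s=2$ a majorant is provided by Talenti's comparison theorem \cite{T76}.

\section{\bf Open problems}

\subsection*{The range of exponents}
Theorem~\ref{th:var} has the best constant, but perhaps not the best range. If $\alpha<n$ and $p>n-\alpha$ then no such inequality is possible, since a set with Hausdorff dimension strictly between $n-\alpha$ and $p$ has positive variational capacity and zero Riesz capacity. Thus the range is exact when $\alpha=2$.

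\begin{problem}
For $2<\alpha<n$, does Theorem~\ref{th:var} hold for all $0 \leq p \leq n-\alpha$?
\end{problem}

Our method does not compare two Riesz capacities whose exponents both lie below $n-2$. That part of the conjecture in \cite{CL24} is not settled here.

\subsection*{Simplices}
Laugesen \cite[Section 2]{L22} suggested that the regular simplex minimizes $p$-capacity among simplices of given volume. For $p \geq n-2$ one can argue by Steiner symmetrization. Theorem~\ref{th:symm} shows that for smaller $p$, such an argument would have to use some special feature of the sets. Our counterexamples are far from convex.

\begin{problem}
For which $p<n-2$ does $1$-symmetrization decrease the $p$-capacity of every convex body, or of every simplex?
\end{problem}

\section{\bf Potential theoretic background} \label{sec:background}

Here we collect the standard facts used later.

\subsection*{Riesz energy}
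See \cite{L72} or \cite[Chapter 4]{BHS19}. The energy $I_p$ is lower semicontinuous under weak convergence of probability measures on a compact set. Hence $V_p$ is continuous along decreasing sequences of compact sets. If $\mu$ and $\nu$ are compactly supported probability measures of finite energy then
\begin{equation} \label{eq:posdef}
I_p(\mu-\nu) \geq 0 ,
\end{equation}
with equality only if $\mu=\nu$. In particular the minimizing, or equilibrium, measure is unique when $V_p(K)<\infty$. If $d-2<p<d$ then the equilibrium measure of the closed unit ball in $\R^d$ has density
\begin{equation} \label{eq:g}
g(\xi)=\text{const.}\,(1-|\xi|^2)^{(p-d)/2} ,
\end{equation}
and its potential is constant on that ball.

\subsection*{Sobolev norms}
Let $0<p<n$ and $s=(n-p)/2$. The space $\dot H^s$ is the completion of $C_c^\infty(\Rn)$ under the norm $\lVert u \rVert=c\lVert (-\Delta)^{s/2}u \rVert_{L^2}$. We choose $c=c(n,s)$ so that a measure $\mu$ has dual norm $\lVert \mu \rVert_*=I_p(\mu)^{1/2}$. The minimax theorem then gives
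\begin{equation} \label{eq:dual}
1/V_p(K)=\inf \{ \lVert u \rVert^2 : u \in C_c^\infty(\Rn), \ u>1 \text{ on } K \} ;
\end{equation}
compare \cite[Chapter 2]{AH96}.

\subsection*{Variational capacity}
We work in $\Rk$ with $k \geq 2$ and $1<\alpha \leq k$, and refer to \cite[Chapters 2, 3, 6]{HKM93}. Put
\[
q=\frac{k-\alpha}{\alpha-1} \geq 0, \qquad
\Phi(r)=\int_r^1 t^{-q-1}\,dt .
\]
Then $\Phi$ is decreasing, $1+q\Phi(r)=r^{-q}$, and
\begin{equation} \label{eq:ballcap}
\vcap_\alpha(\overline{B_r},B_L)=|\mathbb S^{k-1}| \, \big( \Phi(r)-\Phi(L) \big)^{1-\alpha} .
\end{equation}
The capacity is monotone and subadditive. The radius $r_{\alpha,L}(K)$ decreases with $L$, because $\vcap_\alpha^{1/(1-\alpha)}$ is superadditive on nested condensers, and so the limit $r_\alpha(K)$ exists. Schwarz symmetrization of the trial functions shows that
\begin{equation} \label{eq:volume}
r_\alpha(K) \geq \text{the radius of the ball having the same measure as } K .
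\end{equation}

A function is $\alpha$-harmonic if it is a continuous weak solution of $\operatorname{div}(|\nabla u|^{\alpha-2}\nabla u)=0$. Such functions obey the strong maximum principle, and the comparison principle with respect to supersolutions. They are of class $C^1$ by \cite{Le83}. Where $\nabla u \neq 0$ they are smooth and satisfy
\begin{equation} \label{eq:pde}
|\nabla u|^2 \Delta u+(\alpha-2)\,D^2u[\nabla u]=0 .
\end{equation}
Here and below, $X[\xi]$ abbreviates the quadratic form $X[\xi,\xi]$.

If $A \subset B_L$ is a finite union of closed cubes then its capacity is attained by a potential $u \in W^{1,\alpha}_0(B_L) \cap C(\overline{B_L})$. This function takes values in $[0,1]$, equals $1$ on $A$ and $0$ on $\partial B_L$, is $\alpha$-harmonic in $B_L \setminus A$, and is a supersolution in $B_L$.

\section{\bf Differentiating the energy of a configuration} \label{sec:diff}

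In this section and the next, fix $k \geq 2$ and $1<\alpha \leq k$. A configuration is a point $\bx=(x_1,\dots,x_N) \in (\Rk)^N$. A $k \times k$ matrix acts on it by acting on each $x_i$.

Let $J$ range over the antisymmetric matrices $e_a \otimes e_b-e_b \otimes e_a$, where $1 \leq a<b \leq k$. They satisfy
\begin{equation} \label{eq:J}
\sum_J J^2=-(k-1)\,\mathrm{Id}, \qquad \sum_J J\xi \otimes J\xi=|\xi|^2\,\mathrm{Id}-\xi \otimes \xi ,
\end{equation}
for $\xi \in \Rk$. Hence every symmetric $k \times k$ matrix $X$ satisfies
\begin{equation} \label{eq:trace}
(\alpha-1)X[\xi]+\sum_J X[J\xi]=|\xi|^2 \tr X+(\alpha-2)X[\xi] .
\end{equation}
The right side has the same form as in \eqref{eq:pde}. On the left side, each direction depends linearly on $\xi$.

Call a smooth function $E:(\Rk)^N \to \R$ \textbf{admissible} if it is invariant under rotations of $\Rk$ and
\[
\mathcal L_{\bv} E := (\alpha-1)\,D^2E[\bv]+\sum_J D^2E[J\bv] \leq 0
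\]
at every point, for all $\bv \in (\Rk)^N$. By choosing $\bv$ with only one nonzero entry, one sees that the Hessian $X$ of $E$ in any single variable $x_i$ satisfies
\begin{equation} \label{eq:single}
|\xi|^2 \tr X+(\alpha-2)X[\xi] \leq 0, \qquad \xi \in \Rk .
\end{equation}
Averaging over unit vectors $\xi$ gives $\tr X \leq 0$, and so $E$ is superharmonic in each $x_i$.

\begin{lemma}[Riesz energies are admissible] \label{le:pair}
If $0 \leq p \leq p_k(\alpha)$ and the numbers $h_{ij}$ are positive, then
\[
E(\bx)=\sum_{i,j=1}^N G_p\Big( \sqrt{|x_i-x_j|^2+h_{ij}^2} \, \Big)
\]
is admissible.
\end{lemma}

\begin{proof}
Rotational invariance is clear. Consider one term $\phi(x_i-x_j)$, where $\phi(z)=G_p(r)$ and $r^2=|z|^2+h^2$. Put $\xi=v_i-v_j$. Since $Jv_i-Jv_j=J\xi$, formula \eqref{eq:trace} shows that $\mathcal L_{\bv}$ applied to this term equals $|\xi|^2 \Delta\phi+(\alpha-2)D^2\phi[\xi]$. The Hessian of $\phi$ is a positive multiple of $(p+2)r^{-2} z \otimes z-\mathrm{Id}$. Thus we obtain a positive multiple of
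\begin{align*}
&(p+2)\,\frac{|z|^2|\xi|^2+(\alpha-2)(z \cdot \xi)^2}{r^2}-(k+\alpha-2)|\xi|^2 \\
&\qquad \leq \big( (p+2)\max\{1,\alpha-1\}-(k+\alpha-2) \big)|\xi|^2 .
\end{align*}
The last coefficient is nonpositive exactly when $p \leq p_k(\alpha)$, by \eqref{eq:pstar}.
\end{proof}

For $\alpha \geq 2$, the same Hessian calculation underlies the superposition principle for Riesz potentials in Lindqvist and Manfredi \cite{LM08}.

Next we introduce a scale $\lambda>0$, and measure it by the variable $\sigma=\Phi(\lambda)$. For a function $\psi(\bx,\sigma)$, define
\[
\mathcal M_{\bv} \psi=(\alpha-1)\,D^2\psi[(\bv,1)]+\sum_J D^2\psi[(J\bv,0)] .
\]

\begin{lemma}[Rescaling an admissible energy] \label{le:rescale}
If $E$ is admissible then the function
\[
F(\bx,\sigma)=\lambda^{-q}E(\bx/\lambda), \qquad \sigma=\Phi(\lambda),
\]
satisfies $\mathcal M_{\bv} F \leq 0$ at every point, for all $\bv$.
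\end{lemma}

\begin{proof}
Write $t=\lambda^{-q}=1+q\sigma$ and $\by=\bx/\lambda$, so that $F=tE(\by)$. Let primes denote derivatives along a line with direction $(\bv,1)$. Then $t'=q$ and $(1/\lambda)'=1/(\lambda t)$. Hence
\[
\by'=\frac{\by}{t}+\frac{\bv}{\lambda}=:\bb, \qquad \by''=\frac{2\bb}{t}-(q+1)\frac{\by}{t^2} ,
\]
and so
\begin{equation} \label{eq:normal}
D^2F[(\bv,1)]=t\,D^2E[\bb]+(q+1)\,\nabla E \cdot (2\bb-\by/t) ,
\end{equation}
where the derivatives of $E$ are evaluated at $\by$.

Rotational invariance says $\nabla E(\by) \cdot J\by=0$ for all $\by$. Differentiate this identity in a direction $J\mathbf c$ and sum over $J$. By \eqref{eq:J},
\[
\sum_J D^2E[J\by,J\mathbf c]=(k-1)\,\nabla E \cdot \mathbf c .
\]
We use this formula with $\mathbf c=\bb$ and $\mathbf c=\by$. Since $\bv/\lambda=\bb-\by/t$, it gives
\begin{equation} \label{eq:tangential}
\sum_J D^2F[(J\bv,0)]=t\sum_J D^2E[J\bb]-(k-1)\,\nabla E \cdot (2\bb-\by/t) .
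\end{equation}
Multiply \eqref{eq:normal} by $\alpha-1$ and add \eqref{eq:tangential}. The first order terms cancel because $(\alpha-1)(q+1)=k-1$, leaving $\mathcal M_{\bv} F=t\,\mathcal L_{\bb} E \leq 0$.
\end{proof}

\section{\bf Transplanting points and measures} \label{sec:transplant}

Take $L>4R>0$, and let $A \subset \overline{B_R} \subset \Rk$ be a nonempty finite union of closed cubes, with potential $u$ in $B_L$. Put $\rho=r_{\alpha,L}(A) \in (0,R]$. Define the \textbf{radius function} $m:\overline{B_L} \to [\rho,L]$ of $A$ by
\begin{equation} \label{eq:m}
\Phi(m)=\Phi(L)+\big( \Phi(\rho)-\Phi(L) \big)u .
\end{equation}
For a centered ball this definition would give $m(x)=\max\{\rho,|x|\}$. In general $m(x)$ stays within $2R$ of $|x|$, by Lemma~\ref{le:round} in the appendix.

Given $N$ such sets $A_i$, with corresponding $u_i,\rho_i,m_i$, and given an admissible energy $E$, define
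\[
e(\lambda)=\min \{ E(\bx/\lambda) : m_i(x_i)=\lambda\rho_i \text{ for each } i \}, \qquad 1 \leq \lambda \leq \Lambda:=L/(2R) .
\]
The next result says that $\lambda^{-q}e(\lambda)$, as a function of $\Phi(\lambda)$, lies above its chord.

\begin{proposition}[Concavity across level sets] \label{pr:chord}
If $1<\lambda<\Lambda$ and $\theta=\Phi(\lambda)/\Phi(\Lambda)$, then
\[
\lambda^{-q}e(\lambda) \geq (1-\theta)\,e(1)+\theta\,\Lambda^{-q}e(\Lambda) .
\]
\end{proposition}

\begin{proof}
Let $\sigma_1=\Phi(\Lambda)<0$ and
\[
w_i=\Phi(m_i/\rho_i)=\rho_i^q\big( \Phi(m_i)-\Phi(\rho_i) \big) .
\]
This is an affine function of $u_i$. It vanishes on $A_i$ and is less than $\sigma_1$ on $\partial B_L$. Hence it is $\alpha$-harmonic on the open set $\{\sigma_1<w_i<0\} \subset B_L \setminus A_i$. Define compact sets
\[
Y=(\overline{B_L})^N \times [\sigma_1,0], \qquad Z=\{(\bx,\sigma) \in Y : w_i(x_i)=\sigma \text{ for each } i\} .
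\]
With $F$ as in Lemma~\ref{le:rescale}, the number $\lambda^{-q}e(\lambda)$ is the minimum of $F$ on the part of $Z$ where $\sigma=\Phi(\lambda)$.

Let $\ell(\sigma)$ be the affine function that agrees with this minimum at $\sigma_1$ and $0$. Suppose the proposition is false. Then $F-\ell$ is negative somewhere on $Z$, while it is nonnegative at the points of $Z$ with $\sigma=\sigma_1$ or $0$. Thus for small $\varepsilon>0$, every minimum point on $Z$ of
\[
H(\bx,\sigma)=F(\bx,\sigma)-\ell(\sigma)-\varepsilon|\bx|^2
\]
has $\sigma_1<\sigma<0$. Now remove the constraint by minimizing
\[
H+M\sum_{i=1}^N \psi_i^2, \qquad \psi_i=w_i(x_i)-\sigma ,
\]
over $Y$. As $M \to \infty$, every cluster point of the minimizers is a minimum point of $H$ on $Z$. Hence for large $M$ we have a minimizer $(\bx,\sigma)$ at which $\sigma$ and all the values $w_i(x_i)$ lie in $(\sigma_1,0)$. In particular it is an interior point of $Y$. We rule out such a point in two cases.

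\smallskip
\emph{Case 1: $\nabla w_i(x_i) \neq 0$ for every $i$.} Each $w_i$ is then smooth near $x_i$. Choose the constant vectors
\[
v_i=\nabla w_i(x_i)/|\nabla w_i(x_i)|^2 .
\]
At the minimizer, the first derivative of $\psi_i$ vanishes in each of the directions $(\bv,1)$ and $(J\bv,0)$. Therefore
\[
\mathcal M_{\bv}(\psi_i^2)=2\psi_i\,\mathcal M_{\bv}\psi_i=2\psi_i \big( |v_i|^2\Delta w_i+(\alpha-2)D^2w_i[v_i] \big)=0 ,
\]
by \eqref{eq:trace} and \eqref{eq:pde}. Lemma~\ref{le:rescale} gives $\mathcal M_{\bv} H \leq -2\varepsilon(k+\alpha-2)|\bv|^2<0$. Thus the penalized function has a negative second derivative in some direction, which is impossible at an interior minimum.

\smallskip
\emph{Case 2: $\nabla w_i(x_i)=0$ for some $i$.} We use a comparison argument familiar from the theory of viscosity solutions \cite{JLM01}. Freeze all the other variables, and write $f(x)$ for $H$ as a function of the $i$-th point. The penalty term has zero gradient at $x_i$, and so $\nabla f(x_i)=0$. The function
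\[
h(x)=-2M\big( w_i(x_i)-\sigma \big)\big( w_i(x)-w_i(x_i) \big)
\]
is $\alpha$-harmonic near $x_i$. Minimality says that
\begin{equation} \label{eq:touch}
\begin{split}
h(x) &\leq f(x)-f(x_i)+M\big( w_i(x)-w_i(x_i) \big)^2 \\
&=\tfrac12 D^2f(x_i)[x-x_i]+o(|x-x_i|^2) .
\end{split}
\end{equation}
Choose $\varepsilon' \in (0,2\varepsilon)$ such that $X=D^2f(x_i)+\varepsilon'\,\mathrm{Id}$ is invertible, and let $P(x)=\frac12 X[x-x_i]$. The matrix $X$ equals $(\varepsilon'-2\varepsilon)\mathrm{Id}$ plus a positive multiple of a one-variable Hessian of $E$, and so it satisfies \eqref{eq:single}. Hence the continuous vector field $|\nabla P|^{\alpha-2}\nabla P$ has nonpositive divergence away from the single point $x_i$, which makes $P$ a weak supersolution.

By \eqref{eq:touch}, on a small sphere centered at $x_i$ we have $h \leq P-c$ for some $c>0$. The comparison principle gives $h(x_i) \leq P(x_i)-c$. That is absurd, since $h(x_i)=P(x_i)=0$.
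\end{proof}

Letting $L \to \infty$ yields the main tool of the paper.

\begin{proposition}[Transplanting points] \label{pr:points}
Let $E$ be admissible and let $K_1,\dots,K_N \subset \Rk$ be nonempty compact sets. If $\bz$ is a configuration with $|z_i| \leq r_\alpha(K_i)$ for each $i$, then points $x_i \in K_i$ exist such that
\[
E(\bx) \leq E(\bz) .
\]
\end{proposition}

\begin{proof}
Fix $R$ such that each $K_i$ lies in $B_{R-1}$, and take $L$ large.

\smallskip
\emph{Step 1: Choosing the sets $A_i$.} Take a fine grid of closed cubes, of diameter less than $1/L$. Form the union of the cubes that meet $K_i$, adding them one at a time. The capacity in $B_L$ rises from $0$ to at least $\vcap_\alpha(K_i,B_L)$. By subadditivity each step is at most the capacity of one cube, which tends to $0$ with the mesh size since $\alpha \leq k$. Thus if the grid is fine enough, we may stop at a nonempty union $A_i \subset \overline{B_R}$ whose radius $\rho_i=r_{\alpha,L}(A_i)$ is within $1/L$ of $\min\{|z_i|,r_{\alpha,L}(K_i)\}$. Then
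\[
\rho_i \to |z_i| \qquad \text{as } L \to \infty .
\]

\emph{Step 2: Estimating $e(1)$.} By Lemma~\ref{le:round}(i), the configurations in the definition of $e$ satisfy $|x_i/\lambda| \leq 3R$. Hence $e$ is bounded on $[1,\Lambda]$, independently of $L$. Now choose $\lambda=\log\Lambda$. Lemma~\ref{le:round}(ii) provides points with $m_i(x_i)=\lambda\rho_i$ and
\[
|x_i/\lambda-z_i| \leq 6R/\lambda+\big| \rho_i-|z_i| \big| \to 0 .
\]
Therefore $e(\lambda) \leq E(\bz)+o(1)$ as $L \to \infty$.

Since $\lambda^{-q}$ is an affine function of $\Phi(\lambda)$, we have $\lambda^{-q}=1-\theta+\theta\Lambda^{-q}$. So Proposition~\ref{pr:chord} can be rewritten as
\[
e(\lambda) \geq (1-\eta)\,e(1)+\eta\,e(\Lambda), \qquad \eta=\theta\,(\lambda/\Lambda)^q .
\]
Here $\eta \to 0$. Indeed, if $q>0$ then $(\lambda/\Lambda)^q \to 0$, and if $q=0$ then $\theta=\log\lambda/\log\Lambda \to 0$. Consequently
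\[
e(1) \leq E(\bz)+o(1) .
\]

\emph{Step 3: Moving onto the sets $K_i$.} Take a configuration $\bx$ attaining $e(1)$, so that $u_i(x_i)=1$ for each $i$. Suppose $x_i \notin A_i$. By the strong maximum principle, $u_i \equiv 1$ on the component of $B_L \setminus A_i$ that contains $x_i$, and so the boundary of that component lies in $A_i$. Since $E$ is superharmonic in $x_i$, we may move $x_i$ to this boundary without increasing $E$.

Doing so for each $i$ in turn, we arrive at a configuration with energy at most $E(\bz)+o(1)$ and with each $x_i$ within $1/L$ of $K_i$. Pass to a convergent subsequence as $L \to \infty$.
\end{proof}

Because different points may go to different sets, the proposition can be applied to all slices of a conductor at once.

\begin{proposition}[Transplanting measures] \label{pr:measures}
Let $2 \leq k \leq n$, $1<\alpha \leq k$ and $0 \leq p \leq p_k(\alpha)$. Let $u$ be continuous on a compact set $K \subset \Rn$. Let $\mu$ be a compactly supported probability measure on $\Rn$, and let $f$ be continuous on $\supp\mu$. Suppose that for each $(z,y) \in \supp\mu$, the set
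\[
K(z,y)=\{x \in \Rk : (x,y) \in K, \ u(x,y) \geq f(z,y)\}
\]
is nonempty and has $\alpha$-radius at least $|z|$. Then a probability measure $\nu$ on $K$ exists with
\[
I_p(\nu) \leq I_p(\mu) \qquad \text{and} \qquad \int u\,d\nu \geq \int f\,d\mu .
\]
\end{proposition}

\begin{proof}
Write $I^\varepsilon$ for the energy with continuous kernel $G_p(\sqrt{r^2+\varepsilon^2})$. It increases to $I_p$ as $\varepsilon \downarrow 0$. Choose measures $\mu_N \to \mu$ weakly, where $\mu_N$ puts mass $1/N$ at each of $N$ points $(z_i,y_i) \in \supp\mu$, repetitions being allowed.

Apply Proposition~\ref{pr:points} to the sets $K(z_i,y_i)$ and to the energy in Lemma~\ref{le:pair} with $h_{ij}^2=|y_i-y_j|^2+\varepsilon^2$. Putting mass $1/N$ at each of the resulting points $(x_i,y_i)$ gives a measure $\nu_N$ on $K$ with
\[
I^\varepsilon(\nu_N) \leq I^\varepsilon(\mu_N), \qquad \int u\,d\nu_N \geq \int f\,d\mu_N .
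\]
A weak cluster point $\nu^\varepsilon$ as $N \to \infty$ satisfies $I^\varepsilon(\nu^\varepsilon) \leq I_p(\mu)$ and $\int u\,d\nu^\varepsilon \geq \int f\,d\mu$.

Let $\nu$ be a weak cluster point of $\nu^\varepsilon$ as $\varepsilon \to 0$. The integral inequality passes to the limit. For $\varepsilon<\varepsilon'$ we have $I^{\varepsilon'}(\nu^\varepsilon) \leq I_p(\mu)$, and so $I^{\varepsilon'}(\nu) \leq I_p(\mu)$. Monotone convergence as $\varepsilon' \to 0$ completes the proof.
\end{proof}

\section{\bf Stacks of parallel plates} \label{sec:plates}

We turn now to the sets that will provide counterexamples. Fix $p \geq 0$ and an integer $d$ with $d-2<p<d$, and put
\[
\beta=d-p \in (0,2) .
\]
Write points as $(\xi,\eta) \in \R^d \times \R^l$, where $l \geq 1$. Let $D_0$ be the closed unit ball in $\R^d$, with $p$-energy $V_*$ and equilibrium density $g$ as in \eqref{eq:g}.

Take a finite set of heights $\mathcal A \subset \R^l$ containing $0$. For each nonzero $a \in \mathcal A$, take a closed ball $D_a$ in the interior of $D_0$. The corresponding \textbf{stack} is
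\[
K_\delta=\bigcup_{a \in \mathcal A} D_a \times \{\delta a\}, \qquad \delta>0 .
\]
The heights available above a point $\xi \in D_0$ form the set $A(\xi)=\{a : \xi \in D_a\}$. For a finite set $A$, define
\[
W(A)=\max_\omega \sum_{a,b \in A} |a-b|^\beta \omega_a\omega_b ,
\]
the maximum being over weights $\omega_a \geq 0$ with sum $1$. The first order condition at a maximizing $\omega$ is
\begin{equation} \label{eq:first}
\max_{a \in A} \sum_{b \in A} |a-b|^\beta \omega_b=W(A) .
\end{equation}

\begin{proposition}[Energy of a thin stack] \label{pr:stack}
For some constant $c=c(d,p)>0$,
\[
V_p(K_\delta)=V_*-c\,\delta^\beta \int_{D_0} g(\xi)^2\,W(A(\xi))\,d\xi+o(\delta^\beta) \qquad \text{as } \delta \to 0 .
\]
\end{proposition}

The integrand vanishes near $\partial D_0$, since $A(\xi)=\{0\}$ there.

\begin{proof}
For $\eta \in \R^l$, let
\[
\kappa_\eta(\xi)=G_p(|\xi|)-G_p\big( \sqrt{|\xi|^2+|\eta|^2} \, \big) \geq 0 .
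\]
This function is locally integrable on $\R^d$ because $p<d$, and it is $O(|\xi|^{-p-2})$ at infinity, where $p+2>d$. By scaling,
\[
\int_{\R^d} \kappa_\eta\,d\xi=c|\eta|^\beta, \qquad \delta^{-\beta}\kappa_{\delta\eta}(\xi)=\delta^{-d}\kappa_\eta(\xi/\delta) ,
\]
with $0<c<\infty$. Thus we have an approximate identity: if $h$ is integrable then
\begin{equation} \label{eq:approx}
\delta^{-\beta}\,\kappa_{\delta\eta}*h \to c|\eta|^\beta h
\end{equation}
locally uniformly on each open set where $h$ is continuous.

For $a \neq 0$, choose continuous weights $\omega_a(\xi) \geq 0$ on $\R^d$ that are supported in $D_a$ and have sum at most $1$. Let $\omega_0=1-\sum_{a \neq 0}\omega_a$. Define
\[
T_a=\sum_{b \in \mathcal A} |a-b|^\beta\omega_b, \qquad Q=\sum_{a \in \mathcal A}\omega_aT_a, \qquad T(\xi)=\max_{a \in A(\xi)}T_a(\xi) .
\]
The functions $Q$ and $T$ vanish outside the balls $D_a$, $a \neq 0$. Hence $gT$ is bounded, and it is upper semicontinuous since those balls are closed.

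Let $\mu_\delta$ be the probability measure on $K_\delta$ having density $g\omega_a$ on the plate at height $\delta a$. The potential of $g$ equals $V_*$ on $D_0$, and so the potential of $\mu_\delta$ at a point $(\xi,\delta a) \in K_\delta$ is
\begin{equation} \label{eq:potential}
\begin{split}
U_\delta(\xi,\delta a)&=V_*-\sum_{b \neq a} \big( \kappa_{\delta(a-b)}*(g\omega_b) \big)(\xi) \\
&=V_*-c\,\delta^\beta g(\xi)T_a(\xi)+o(\delta^\beta) .
\end{split}
\end{equation}
The error is uniform on $K_\delta$, by \eqref{eq:approx}. Indeed, $g\omega_b$ is continuous on $\R^d$ when $b \neq 0$. The term with $b=0$ occurs only when $a \neq 0$, and then $\xi$ stays away from $\partial D_0$. Integrating \eqref{eq:potential} gives the upper bound
\begin{equation} \label{eq:upper}
V_p(K_\delta) \leq I_p(\mu_\delta)=V_*-c\,\delta^\beta\int g^2Q\,d\xi+o(\delta^\beta) .
\end{equation}

For a lower bound, let $\nu_\delta$ be the equilibrium measure of $K_\delta$. Its energy is at most $V_*$, and each weak cluster point as $\delta \to 0$ is supported on $D_0 \times \{0\}$. Lower semicontinuity and uniqueness force $\nu_\delta$ to converge weakly to $g\,d\xi$. Therefore
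\[
\limsup_{\delta \to 0}\int g(\xi)T(\xi)\,d\nu_\delta \leq \int g^2T\,d\xi .
\]
Combining this with \eqref{eq:posdef}, \eqref{eq:potential} and \eqref{eq:upper}, we find
\begin{equation} \label{eq:lower}
V_p(K_\delta) \geq 2\int U_\delta\,d\nu_\delta-I_p(\mu_\delta) \geq V_*-c\,\delta^\beta\int g^2(2T-Q)\,d\xi+o(\delta^\beta) .
\end{equation}

It remains to choose the weights. Fix maximizing weights for each of the finitely many sets $A(\xi)$. As functions of $\xi$ they are locally constant off the null set $S=\bigcup_{a \neq 0}\partial D_a$, and by \eqref{eq:first} they give $T=Q=W(A(\xi))$. To make them continuous, multiply the weights with $a \neq 0$ by $\min\{1,j\operatorname{dist}(\xi,S)\}$. As $j \to \infty$, the integrals in \eqref{eq:upper} and \eqref{eq:lower} both tend to $\int g^2W(A(\xi))\,d\xi$, by dominated convergence.
\end{proof}

The next lemma exhibits two heights that contribute more together than they do separately.

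\begin{lemma}[Two cooperating heights] \label{le:heights}
Suppose either $1<\beta<2$ and $l=1$, or else $\beta=1$ and $l=2$. Then there is a finite set $A_0 \subset \R^l$ containing $0$, and there are distinct points $a_+,a_- \notin A_0$, such that $A_0 \cup \{a_+\}$ and $A_0 \cup \{a_-\}$ are congruent and the numbers
\[
W_0=W(A_0), \qquad W_1=W(A_0 \cup \{a_\pm\}), \qquad W_2=W(A_0 \cup \{a_+,a_-\})
\]
satisfy $W_2-W_0>2(W_1-W_0)$.
\end{lemma}

\begin{proof}
In the first case take $A_0=\{0\}$ and $a_\pm=\pm1$. Then $W_0=0$, $W_1=1/2$ and $W_2 \geq 2^{\beta-1}>1$.

In the second case take the vertices of a square, with $A_0=\{(0,0),(2,0)\}$ and $a_\pm=(1,\pm1)$. Then $W_0=1$. If weight $t$ is placed at $a_+$ then the rest is best divided equally between the points of $A_0$, and so
\[
W_1=\max_{0 \leq t \leq 1}\big( (1-t)^2+2\sqrt2\,t(1-t) \big)=\frac{2}{2\sqrt2-1}<1.1 .
\]
Equal weights on the four vertices give $W_2 \geq (1+\sqrt2)/2>1.2$.
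\end{proof}

\section{\bf Proof of Theorem~\ref{th:var}} \label{sec:varproof}

Let $r=r_\alpha(K)$, which we may assume is positive, and let $\mu$ be the $p$-equilibrium measure of $\overline{B_r}$. Apply Proposition~\ref{pr:measures} with $k=n$ and $u=f=0$. It provides a probability measure $\nu$ on $K$ with
\[
V_p(K) \leq I_p(\nu) \leq I_p(\mu)=V_p(\overline{B_r}) .
\]
Hence $C_p(K) \geq C_p(\overline{B_r})=r\,C_p(\overline{B_1})$.

\section{\bf Proof of Theorem~\ref{th:symm}} \label{sec:symmproof}

The range $p \geq n-2$ is the classical theorem. (Its proof for $p>0$ is recalled in the next section, and the case $n=2$, $p=0$ is in \cite{PS51}.) Two ranges remain.

\subsection*{The inequality holds when $0 \leq p \leq k-2$}
Here $k \geq 2$, and we take $\alpha=2$, so that $p \leq p_k(2)$. Let $\mu$ be any probability measure on $K^\sharp$. If $(z,y) \in K^\sharp$ then the slice of $K$ at $y$ is nonempty, and its measure is at least that of a ball of radius $|z|$. By \eqref{eq:volume}, its $2$-radius is at least $|z|$. Proposition~\ref{pr:measures} with $u=f=0$ now gives $V_p(K) \leq I_p(\mu)$. Minimizing over $\mu$ shows $C_p(K) \geq C_p(K^\sharp)$.

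\subsection*{The inequality fails when $k-2<p<n-2$}
Let $d$ be the largest integer less than $p+2$. Then $d \geq k$ and $\beta=d-p \in [1,2)$. If $p$ is not an integer then $\beta>1$ and $n \geq d+1$, and we take $l=1$. If $p$ is an integer then $\beta=1$ and $n \geq p+3=d+2$, and we take $l=2$. In either case, identify $\R^d \times \R^l$ with the span of the first $d+l$ coordinate axes in $\Rn$. The symmetrized variables are then the first $k$ coordinates of $\xi$.

Take the heights $\mathcal A=A_0 \cup \{a_+,a_-\}$ from Lemma~\ref{le:heights}. If $A_0$ contains a nonzero height, give it the centered plate of radius $1/2$. For $0<r<1/6$, give the heights $a_\pm$ the disjoint plates
\[
D_{a_\pm}=\{\xi \in \R^d : |\xi \mp 2re_1| \leq r\} .
\]
Let $K_\delta$ be the resulting stack.

Each $k$-dimensional slice meets at most one plate, since the heights are distinct, and the intersection is a $k$-dimensional ball. Thus symmetrization simply slides the two small plates to the center. In other words, $K_\delta^\sharp$ is the stack in which both $D_{a_+}$ and $D_{a_-}$ are replaced by $\{|\xi| \leq r\}$. Applying Proposition~\ref{pr:stack} to the two stacks, we obtain
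\[
\lim_{\delta \to 0}\frac{V_p(K_\delta)-V_p(K_\delta^\sharp)}{c\,\delta^\beta}
=(W_2-W_0)\int_{|\xi| \leq r}g^2\,d\xi-2(W_1-W_0)\int_{D_{a_+}}g^2\,d\xi .
\]
The ratio of the two integrals tends to $1$ as $r \to 0$. So by Lemma~\ref{le:heights}, we may fix $r$ such that the right side is positive. For small $\delta$ it follows that
\[
C_p(K_\delta^\sharp)>C_p(K_\delta) .
\]

Finally, cover $K_\delta$ by finitely many small closed balls centered on it, and call their union $K$. If the balls are small enough then $C_p(K)<C_p(K_\delta^\sharp)$, by continuity of capacity along decreasing compact sets. Since $K_\delta^\sharp \subset K^\sharp$, we conclude $C_p(K)<C_p(K^\sharp)$, which proves the theorem.

\medskip
\noindent\textbf{Polarization.} Polarizing $K_\delta$ with respect to the hyperplane $\xi_1=0$ moves one small plate over the other and leaves the remaining plates fixed. By Proposition~\ref{pr:stack}, the energy drops by
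\[
c\,\delta^\beta(W_2+W_0-2W_1)\int_{D_{a_+}}g^2\,d\xi+o(\delta^\beta) .
\]
Hence polarization can increase $p$-capacity whenever $0 \leq p<n-2$.

\section{\bf Proof of Theorem~\ref{th:sob}} \label{sec:sobproof}

Put $p=n-2s \in (0,n)$, so that condition (ii) says $p \geq n-2$ or $p \leq k-2$. The requirement that $v$ be radial in $x$ can be ignored, because averaging $v$ over orthogonal transformations of $x$ preserves both inequalities in (i).

\subsection*{Statement (i) holds when $s \leq 1$}
Take $v=u^\sharp$. For $s=1$, the inequality $\lVert u^\sharp \rVert \leq \lVert u \rVert$ is the classical one \cite[Chapter 6]{Ba19}. For $s<1$, the squared norm is a multiple of
\[
\iint \frac{|u(\zeta)-u(\zeta')|^2}{|\zeta-\zeta'|^{n+2s}}\,d\zeta d\zeta' ,
\]
which does not increase when $u$ is replaced by its positive part. On each pair of distinct slices the kernel is an integrable, decreasing function of $|x-x'|$. Expand the square and apply the Riesz rearrangement inequality.

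\subsection*{Statement (i) holds when $p \leq k-2$}
Write $\mathcal P$ for the cone of nonnegative functions in $C_c^\infty(\Rn)$. Let $\varphi \in \mathcal P$ have integral $1$. We apply Proposition~\ref{pr:measures} with $\alpha=2$, $\mu=\varphi\,d\zeta$, $f=u^\sharp$, and with $K$ a large closed ball.

To verify the hypothesis, take $(z,y) \in \supp\mu$ and put $t=u^\sharp(z,y)$. If $t>0$ then $(z,y) \in \{u \geq t\}^\sharp$, and so $r_2(K(z,y)) \geq |z|$ by \eqref{eq:volume}. If $t=0$ then $K(z,y)$ contains a ball of radius $|z|$ on which $u(\cdot,y)$ vanishes, provided $K$ was chosen large enough. The proposition gives
\[
\int u^\sharp\varphi\,d\zeta \leq \int u\,d\nu \leq \lVert u \rVert\,I_p(\nu)^{1/2} \leq \lVert u \rVert\,\lVert \varphi \rVert_* .
\]
By homogeneity the outer inequality holds for all $\varphi \in \mathcal P$. Hence
\[
\mathcal N(\tau)=\inf_{\varphi \in \mathcal P}\Big( \lVert u \rVert\,\lVert \tau+\varphi \rVert_*-\int u^\sharp\varphi\,d\zeta \Big)
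\]
defines a sublinear functional on the dual of $\dot H^s$, with $|\mathcal N(\tau)| \leq \lVert u \rVert\,\lVert \tau \rVert_*$. The Hahn--Banach theorem provides a linear functional lying below $\mathcal N$. It is represented by some $v \in \dot H^s$ with $\lVert v \rVert \leq \lVert u \rVert$. For each $\varphi \in \mathcal P$,
\[
-\int v\varphi\,d\zeta \leq \mathcal N(-\varphi) \leq -\int u^\sharp\varphi\,d\zeta ,
\]
and so $v \geq u^\sharp$ almost everywhere.

\subsection*{Statement (i) fails otherwise}
We show that (i) implies $C_p(K^\sharp) \leq C_p(K)$ for every compact $K$. The counterexample in Section~\ref{sec:symmproof} then excludes $k-2<p<n-2$.

We may assume $V_p(K^\sharp)<\infty$. Let $u \in C_c^\infty(\Rn)$ satisfy $u>1$ on $K$. Then $u \geq 1$ on $K+\overline{B_\varepsilon}$ for some $\varepsilon>0$. The Brunn--Minkowski inequality in the slices shows that $(K+\overline{B_\varepsilon})^\sharp \supset K^\sharp+\overline{B_\varepsilon}$. Thus the majorant $v$ is at least $1$ almost everywhere on $K^\sharp+\overline{B_\varepsilon}$.

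Mollify the equilibrium measure of $K^\sharp$ to obtain a smooth probability density $\varphi$ supported in that neighborhood. Mollification does not increase the dual norm, and so
\[
1 \leq \int v\varphi\,d\zeta \leq \lVert v \rVert\,\lVert \varphi \rVert_* \leq \lVert u \rVert\,V_p(K^\sharp)^{1/2} .
\]
Taking the infimum over $u$ and using \eqref{eq:dual} gives $V_p(K) \leq V_p(K^\sharp)$, as required.

\appendix

\section{\bf Level sets are nearly spherical}

The following estimate was used in Proposition~\ref{pr:points}. It rests on Alexandrov's reflection method.

\begin{lemma} \label{le:round}
Let $A \subset \overline{B_R}$ and $L>4R$, and let $u$, $\rho$ and $m$ be as in \eqref{eq:m}.
\begin{enumerate}
\item[(i)] $\big| m(x)-|x| \big| \leq 2R$ for all $x \in \overline{B_L}$.
\item[(ii)] If $\rho \leq |z| \leq L/2$ then a point $x$ exists with $m(x)=|z|$ and $|x-z| \leq 6R$.
\end{enumerate}
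\end{lemma}

\begin{proof}
First we show that
\begin{equation} \label{eq:levelradius}
r_{\alpha,L}(\{m \leq r\})=r, \qquad \rho<r<L .
\end{equation}
The set in question is $\{u \geq \tau\}$, where $\tau=(\Phi(r)-\Phi(L))/(\Phi(\rho)-\Phi(L))$. Its potential is $\min\{u/\tau,1\}$. Testing the equation for $u$ against $\min\{u,\tau\}-\tau u$, which vanishes on $A$ and on $\partial B_L$, gives
\[
\int_{\{u<\tau\}}|\nabla u|^\alpha\,dx=\tau\int_{B_L}|\nabla u|^\alpha\,dx .
\]
Hence $\{u \geq \tau\}$ has capacity $\tau^{1-\alpha}\vcap_\alpha(A,B_L)$, and \eqref{eq:levelradius} follows from \eqref{eq:ballcap}.

Next we show that
\begin{equation} \label{eq:reflect}
m(x) \leq m(x') \qquad \text{whenever } |x|+2R<|x'| \leq L .
\end{equation}
The hyperplane bisecting $x$ and $x'$ lies at distance
\[
\frac{|x'|^2-|x|^2}{2|x'-x|} \geq \frac{|x'|-|x|}{2}>R
\]
from the origin. Thus $u$ is $\alpha$-harmonic in the cap of $B_L$ beyond this hyperplane. The reflection of the cap lies in $B_L$, and so the reflection of $u$ is a supersolution in the cap. It agrees with $u$ on the flat part of the boundary, and is at least $u=0$ on the curved part. The comparison principle gives $u(x) \geq u(x')$, which is \eqref{eq:reflect}.

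(i) If $m(x)<r<L$ then $\{m \leq r\}$ contains all points of norm less than $|x|-2R$, by \eqref{eq:reflect}, and so $r \geq |x|-2R$ by \eqref{eq:levelradius}. If $\rho<r<m(x)$ then $\{m \leq r\}$ contains no point of norm greater than $|x|+2R$, and so $r \leq |x|+2R$. Let $r \to m(x)$ in each case. The first bound is trivial when $m(x)=L$, and the second is trivial when $m(x)=\rho$ because $\rho \leq R$.

(ii) Suppose $|z| \geq 2R$. On the ray through $z$, part (i) gives $m \leq |z|$ at radius $|z|-2R$ and $m \geq |z|$ at radius $|z|+2R$. The desired point lies in between. If $|z|<2R$ then take any $x$ with $m(x)=|z|$. Part (i) gives $|x| \leq 4R$, and so $|x-z| \leq 6R$.
\end{proof}

\end{document}
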